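\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rC}{\rho_{\C}}
\newcommand{\rT}{\rho_{\triangle}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\fB}{\mathfrak B}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm-others}{Theorem}

\title{The exact discrepancy density for planar zero packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
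The planar discrepancy density $\rC$ measures how well, in mean square, the modulus of an entire function can follow a Gaussian weight. Hedenmalm conjectured, following Abrikosov, that the optimum is attained when the zeros form an equilateral triangular lattice. We prove this, so that $\rC=0.061203\ldots$. This gives the sharp mean square bound for Fock projections of bounded functions, the planar counterpart of the universal asymptotic variance $\Sigma^2$. We also show that periodic minimizers with $N$ zeros are locally triangular outside $O(\sqrt N)$ defects. The proof calibrates the energy on the Voronoi cells of the zeros, with a multiplier that depends nonlinearly on the competitor.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The planar discrepancy density}
If $f$ is entire, then $\log|f|$ is harmonic away from the zeros, so $|f(z)|e^{-|z|^2/2}$ cannot be a positive constant. Hedenmalm's problem of \emph{geometric zero packing} \cite{H} asks how close to constant it can be. The answer is the number
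\[
\rC=\liminf_{R\to\infty}\inf_f\frac1{R^2}\int_{\D(0,R)}\big(|f(z)|e^{-|z|^2/2}-1\big)^2dA(z),
\]
where $f$ runs over the polynomials and $dA=dxdy/\pi$. The weight $e^{-|z|^2}$ of \cite{H,W} gives the same number after a dilation. The \emph{tight} density $\rC^*$ is defined in the same way, with the integral of $(|f|e^{-|z|^2/2}-1_{\D(0,R)})^2$ over $\C$.

\begin{thm-others}[Wennman \cite{W}] We have $\rC=\rC^*$.\end{thm-others}

Put $a_0=\pi/(2\sqrt3)$, and let $\sigma$ be the Weierstrass sigma function of the lattice $2\sqrt{a_0}\,(\Z+e^{i\pi/3}\Z)$. The function $w=|\sigma(z)|e^{-|z|^2/2}$ is periodic, and the Voronoi hexagon $\mathfrak H$ of the origin has $dA$-measure one. The best constant multiple of $\sigma$ shows that $\rC\le\rT$, where
\[
\rT=1-\Big(\int_{\mathfrak H}w\,dA\Big)^2\Big/\int_{\mathfrak H}w^2dA=0.061203\ldots.
\]
This bound and its numerical value are from \cite{H,W}. Hedenmalm conjectured equality and attributed the conjecture to Abrikosov. Our main result confirms it.

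\begin{thm}\label{thm:main} We have $\rC=\rT$.\end{thm}

\subsection{The Fock projection and periodic minimizers}
The hyperbolic version $\rho_{\mathbb H}$ of the density satisfies $1-\rho_{\mathbb H}=\Sigma^2$, where $\Sigma^2$ is the universal asymptotic variance of Bergman projections of bounded functions \cite{AIPP,H,W}. This constant governs the dimension of quasicircles with small dilatation \cite{I}. Theorem~\ref{thm:main} evaluates its planar counterpart. Let
\[
\Pi F(z)=\int_\C K(z,\zeta)F(\zeta)\,dA(\zeta),\qquad K(z,\zeta)=e^{z\bar\zeta-|z|^2/2-|\zeta|^2/2}.
\]

\begin{cor}\label{cor:proj}
We have
\[
\max_{\|F\|_\infty\le1}\ \limsup_{R\to\infty}\frac1{R^2}\int_{\D(0,R)}|\Pi F|^2dA=1-\rT .
\]
\end{cor}

Both results come from a periodic statement. For even $N$, let $\mathcal H_N$ be the space of functions $u=fe^{-|z|^2/2}$, with $f$ entire, such that $u(z)=e^{i\operatorname{Im}(z\bar\omega)}u(z-\omega)$ for all $\omega\in\sqrt{\pi N}\,\Z[i]$. It has dimension $N$, and each $u\ne0$ has $N$ zeros on the corresponding torus $\mathbb T_N$. Put
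\[
E_N(u)=\int_{\mathbb T_N}(|u|-1)^2dA .
\]
For a triangle with sides $2\sqrt{a_i}$, $i=1,2,3$, let $\cD=\sum_i(a_i-a_0)^2$.

\begin{thm}\label{thm:periodic}
There is $c_0>0$ such that, for large even $N$, every minimizer $u$ of $E_N$ on $\mathcal H_N$ has simple zeros and satisfies
\[
\rT N+c_0\sum\min\{1,\cD\}\le E_N(u)\le\rT N+O(\sqrt N).
\]
The sum runs over the $2N$ triangles of a Delaunay triangulation of the zeros.
\end{thm}

\subsection{Relation to Bose--Einstein condensates and Coulomb systems}
Replacing $|f|$ by $|f|^\beta$ gives a family of problems, of which ours is the case $\beta=1$. The case $\beta=2$ is Abrikosov's quartic problem \cite{A,ABN}. It was recently solved by Di Fratta and Slastikov \cite{DS} and by Cheng \cite{C}, on the basis of the Gaussian Fourier certificate of \cite{O1}. They write the quartic energy as a Gaussian sum by Parseval's identity, a step that is not available for $\int|u|$. We do not use these results.

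The closest work in method concerns the Coulomb energy of point charges, for which OpenAI \cite{O2} and Muratov and Simon \cite{MS1,MS2} give computer-assisted proofs that the triangular lattice is optimal. Our geometric framework is the one found there:
\begin{itemize}
\item the points of a periodic minimizer are separated first;
\item the Voronoi cells are cut into signed right triangles;
\item the trial function depends on the distance to the centre and on the length of the ray (the matching of rays of equal length is in \cite{MS1,MS2});
\item multiples of area, angle and number of edges are subtracted, an idea going back to Fejes T\'oth \cite{FT}.
\end{itemize}
Comparison with a circular cell is classical for Coulomb systems \cite{LN}.

Our energy is neither quadratic nor convex in $\log|u|$, and it stays bounded when zeros collide. Three further ingredients deal with this. The zeros are separated by the second variation, which bounds local integrals of $1/|u|$. The multiplier is truncated where $|u|$ is small. Finally, the exact multiplier of the lattice is not explicit, so we split it into an explicit part, used everywhere, and a small correction, used only at nearly equilateral triangles. We make no claim about $\rho_{\mathbb H}$ or about other exponents $\beta$.

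\subsection{Notation and numerical conventions}
By $\Delta$ we mean the usual Laplacian. In polar coordinates, $s$ is the \emph{squared} radius and $\vt$ the angle, so that $dA=ds\,d\vt/2\pi$. Along a ray a prime means $d/ds$. Thus the radial part of $\nabla F\cdot\nabla G$ is $4sF'G'$.

The numerical inequalities below concern explicit functions of one variable and their integrals. They were evaluated by hand, from power series and short quadratures, and have not been machine-certified. Where the margin is small we list rounded values for checking.

\section{Preliminaries}

\subsection{Separation of the zeros}
On bounded functions with the quasi-periodicity of $\mathcal H_N$, the operator $\Pi$ acts as the orthogonal projection onto $\mathcal H_N$.

\begin{lemma}\label{lem:sep}
Let $N$ be large and let $u$ minimize $E_N$. Then $|u|\le2$. Counting multiplicity, no closed disk of radius $\sqrt{0.07}$ contains two zeros, and none of radius $0.6$ contains three.
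\end{lemma}

\begin{proof}
Small non-zero elements have energy below $N$, so $u\neq0$. The first variation gives $u=\Pi(u/|u|)$, whence $|u|\le2$. For $u_1\in\mathcal H_N$, the mean of $|u+\zeta u_1|-|u|$ over $|\zeta|=\epsilon$ is non-negative and asymptotic to $\epsilon^2|u_1|^2/(4|u|)$. Minimality and Fatou's lemma give $\int|u_1|^2/|u|\le2\int|u_1|^2$.

Take for $u_1$ the periodization of $K(\cdot,z_0)$, and move $z_0$ to the origin by a magnetic translation. For large $N$, uniformly in $z_0$,
\begin{equation}\label{eq:stab}
\int_{s<9}\frac{e^{-s/2}}{|f|}\,dA\le2.001,\qquad u=fe^{-s/2}.
\end{equation}
Write $f=\sum f_nz^n$, and let $F_n(s)$ be the angular Fourier coefficients of $u/|u|$. Then $n!f_n=\int_0^\infty F_ns^{n/2}e^{-s/2}ds$ and $\sum|F_n|^2=1$. The Cauchy--Schwarz inequality with weight $se^{-s/2}$ gives
\begin{equation}\label{eq:coef}
\sum_{n\ge1}n\,n!\,2^{-n}|f_n|^2\le4 .
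\end{equation}

Suppose that $f=(z^2-x)\tilde f$ with $0\le x\le0.07$. By \eqref{eq:stab}, $x>0$. We have $\tilde f=\sum_{n\ge2}f_n(z^{n-2}+xz^{n-4}+\cdots)$, and the bracket has modulus at most $(s+x)^{n/2-1}$. So \eqref{eq:coef} gives $|\tilde f|\le2.002\,e^{0.255s}$ for $s\le0.2$. The circle mean $m(s)$ of $1/|z^2-x|$ satisfies $\int_0^{0.2}sm\,ds\le0.2$ and
\[
\int_0^{0.2}m\,ds=\log\frac{0.8}{x}-\sum_{n\ge1}\binom{2n}{n}^2\frac{(5x/4)^{2n}}{2n}\ge2.42 .
\]
Here the logarithm is found in elliptic coordinates for $z^2$ with foci $0$ and $x$, and the sum comes from the binomial series.

The weights in \eqref{eq:coef} are at least $(9/4)^{n-2}$, and $|f_0|\le0.141$. Hence the quadratic mean of $f$ on $s=9/4$ is at most $2.002\,s$. By Jensen's formula, the geometric circle means of $|f|$ are at most $2.002\,s$ for $0.2\le s\le9/4$. For larger $s$ we use $|u|\le2$. Since $\int_{0.2}^{9/4}e^{-s/2}ds/s>1.644$, the integral in \eqref{eq:stab} exceeds
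\[
(2.42-0.755\cdot0.2+1.644)/2.002+0.0526>2.007,
\]
a contradiction.

Now suppose that $f$ has three zeros in $s\le0.36$. The weights are also at least $\frac94(8/3)^{n-3}$, and $|f_0|\le2$. As before, the geometric means are at most $1.411\max\{s,0.36\}^{3/2}$ for $s\le8/3$. The integral in \eqref{eq:stab} then exceeds $(1.525+1.343)/1.411>2.03$.
\end{proof}

\subsection{The circular cell}
Let $p(s)=\frac12(\log s+1-s)$ and $W=\lambda e^{p}$, where $\lambda>0$ is fixed by $\int_0^1(W^2-W)ds=0$. Then
\[
\lambda=1.14352\ldots,\qquad\kappa:=2\lambda(\lambda-1)=0.32824\ldots,\qquad\rho_\circ:=\int_0^1(W-1)^2ds=0.06074\ldots.
\]
Put $\widehat W(s)=W(\min\{s,1\})$ and $\hat p(s)=p(\max\{s,1\})$, so that $W=\widehat We^{\hat p}$. Define
\begin{gather*}
V=2\widehat W(\widehat W-1),\quad h(s)=-\int_0^sV,\quad H(s)=\int_s^1\frac{h(x)}{2x}dx,\quad b(s)=\kappa(1-s)-h(s),\\
e(s)=\int_0^s\big((\widehat W-1)^2+\kappa\hat p\big)+(1-s)\big((\lambda-1)^2+H(s)\big)-\rho_\circ .
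\end{gather*}
Then $H,b\ge0$. For $s\ge1$ we have $H=-\kappa p$ and $b=0$. Moreover $e(1)=e'(1)=0$ and $e''=(1-s)V/s+(1+s)h/(2s^2)$.

With $\Phi(g)=(e^g-1)^2$, the Taylor remainder of $\Phi$ at $\log\widehat W$ is
\[
\fB(s,y)=\Phi(\log\widehat W+y)-\Phi(\log\widehat W)-Vy=\widehat W^2(e^{2y}-1-2y)-2\widehat W(e^y-1-y).
\]
We write $Q=\fB_{yy}(s,0)=4\widehat W^2-2\widehat W$, and note that $\fB_{yy}\ge-1/4$. Termwise integration gives
\begin{equation}\label{eq:Q}
\int_0^1Q=1.8785,\qquad\int_0^1Qp=-0.1365,\qquad\int_0^1Q\log s\,ds=-0.9295 .
\end{equation}

\subsection{The triangular lattice}
We write $\av{\cdot}$ and $\|\cdot\|$ for the integral and the $L^2$-norm on $(\mathfrak H,dA)$. The symbol $\fint$ denotes the mean over $\partial\mathfrak H$ with respect to $\vt$. On $\partial\mathfrak H$, the number $\tau=|z|^2$ varies between $a_0=0.9069$ and $S_0=4a_0/3=1.2092$.

Let $u_\triangle$ be the optimal multiple of $\sigma e^{-s/2}$, and put $\varphi_0=\log|u_\triangle|-\log W$. The Eisenstein series of the lattice are $G_6=5.86303\,(4a_0)^{-3}$ and $|G_{6n}|\le6.01\,(4a_0)^{-3n}$ for $n\ge2$. Since $\log(\sigma/z)=-\sum G_{6n}z^{6n}/6n$,
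\[
\varphi_0=P_0+U_0,\qquad P_0=-c\operatorname{Re}z^6,\qquad c=0.0204698,
\]
with $U_0$ harmonic. Let $\gamma=U_0(0)$, and let $r\,d\vt$ be the outward flux of $\nabla U_0$ through $\partial\mathfrak H$, so that $\fint r=0$. The series and the formula $\fint\tau^{n+1}=a_0^n\int_0^1(1+x^2/3)^ndx$ give
\begin{equation}\label{eq:U0}
|U_0-\gamma|\le0.00023\,s^6,\quad|r|\le0.0032\,\tau^6,\quad\|\nabla U_0\|\le0.00105,\quad\|\nabla\varphi_0\|\le0.0543 .
\end{equation}
Put $\Gamma=\varphi_0+\hat p$ and $E=\fB_y(s,\Gamma)$. Optimality of the multiple says that
\begin{equation}\label{eq:gamma}
\av E+\fint b=0 .
\end{equation}

\begin{lemma}\label{lem:Gamma}
We have $-0.0021\le\gamma\le-0.0018$, and
\[
\|\Gamma\|\le0.0064,\quad-0.0181\le\Gamma\le0.0256,\quad|\Gamma|\le0.0021+0.021s^3,\quad|E|\le3.06|\Gamma| .
\]
\end{lemma}

\begin{proof}
Integration gives $\av{\Gamma-\gamma}=0.00123$, $\|P_0\|^2\le4.265\cdot10^{-5}$ and $\av{2P_0\hat p+\hat p^2}\le-2.9\cdot10^{-6}$. Hence $\|\Gamma-\gamma\|\le0.0064$. Also $P_0\ge|\hat p|$ where $s>1$, and
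\begin{equation}\label{eq:max}
cs^3+\hat p(s)\le0.02665,\qquad s\le3/2 .
\end{equation}
These facts give the bounds on $\Gamma$ for every trial value of $\gamma$ in the stated interval. For such values, $E=Q\Gamma+E_1$ with $-0.07\,\Gamma^2\le E_1\le4.2\,\Gamma^2$, which gives the bound on $E$.

The function $\Gamma-\gamma$ has zero circle means for $s\le a_0$, and $Q$ is nearly equal to $Q(1)=2.9435$ beyond. This gives $0.00359\le\av{Q(\Gamma-\gamma)}\le0.00364$. Since $\av Q=1.879$ and $0\le\fint b\le6\cdot10^{-5}$, the left side of \eqref{eq:gamma} changes sign on the interval. It has only one zero.
\end{proof}

By \eqref{eq:gamma} there is a unique $M$ with $M(0)=0$ and
\begin{equation}\label{eq:M}
\tfrac12\av{\nabla M\cdot\nabla\psi}+\av{E\psi}+\fint b\psi=0,\qquad\psi\in H^1(\mathfrak H).
\end{equation}
It has all the symmetries of $\mathfrak H$. The correction mentioned in the introduction is
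\[
C=M-2\kappa(U_0-\gamma).
\]

\begin{lemma}\label{lem:C}
The functions $M$ and $C$ are Lipschitz, and
\[
\|\nabla M\|\le0.0067,\qquad\|\nabla C\|\le0.0074,\qquad|C|\le0.0064 .
\]
For $s\le a_0$, the circle means of $C$ have modulus at most $0.0019\,s^{3/2}$.
\end{lemma}

\begin{proof}
Let $\tilde b=b$ for $s\ge a_0$, and $\tilde b=b(a_0)s/a_0$ otherwise. Define $M_1$ by $2sM_1'=\tilde b$ and $M_1(0)=0$. Since $b(a_0)\le2.1\cdot10^{-4}$ and $|b'|\le0.79(1-s)^2$ on $[a_0,1]$,
\[
0\le M_1\le1.2\cdot10^{-4},\qquad\|\nabla M_1\|\le1.6\cdot10^{-4},\qquad\|\tilde b'\|\le0.001.
\]
As $\fint b\psi=\av{(\tilde b\psi)'}$, the function $\tilde M=M+M_1$ is a periodic solution of $\frac12\Delta\tilde M=\tilde E$, where $\tilde E=E+\tilde b'$ is bounded and $\|\tilde E\|\le0.0206$.

The dual lattice has six shortest vectors $\xi$, with $|\xi|^2=16a_0$. The other non-zero ones satisfy $|\xi|^2\ge48a_0$ and $\sum|\xi|^{-4}\le1.712/(16a_0)^2$. The mean of the six shortest exponentials differs from the Bessel function $J_0=J_0(4\sqrt{a_0s})$ by at most $0.043$ in norm, because $|J_n(x)|\le(x/2)^n/n!$. So the corresponding Fourier coefficient $\epsilon_1$ of $\tilde E$ is within $8.9\cdot10^{-4}$ of $\av{\tilde E(J_0+0.4)}$.

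On $s>a_0$ we have $|J_0+0.4|\le0.023$, and this region contributes at most $1.5\cdot10^{-4}$. On $s<a_0$ only $\gamma Q+E_1+\tilde b'$ contributes. Since $\int_0^{a_0}Q(J_0+0.4)ds=0.35$, this contribution lies between $-7.7\cdot10^{-4}$ and $5.5\cdot10^{-4}$. Thus $|\epsilon_1|\le0.00182$. By Parseval's identity and the Cauchy--Schwarz inequality,
\[
\|\nabla\tilde M\|^2\le\frac{\|\tilde E\|^2}{12a_0}+\frac{\epsilon_1^2}{a_0}\le0.00654^2,\qquad
|\tilde M-\av{\tilde M}|\le\frac{12|\epsilon_1|+2\sqrt{1.712}\,\|\tilde E\|}{16a_0}\le0.00523 .
\]
Green's formula for $\log|u_\triangle|$ and \eqref{eq:M} give
\begin{equation}\label{eq:meanM}
\av M=\tfrac12\av{\nabla M\cdot\nabla\log|u_\triangle|}=-\av{E(p+\varphi_0)}-\fint b(p+\varphi_0).
\end{equation}
Here $p+\varphi_0=p1_{s<1}+\Gamma$, so \eqref{eq:Q} and Lemma~\ref{lem:Gamma} yield $|\av M|\le5\cdot10^{-4}$. With \eqref{eq:U0}, the three bounds follow.

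Finally, the circle means $\bar E$ of $E$ satisfy $|\bar E|\le|\gamma Q|+|\bar E_1|\le0.0085\sqrt s$, and those of $C$ satisfy $2s\bar C'=\int_0^s\bar E$.
\end{proof}

\section{The Energy Along Rays}

From now on $N$ is large, $u$ is a minimizer of $E_N$ with zeros $z_j$, and $g=\log|u|$.

\subsection{Wedges and flags}
Fix a periodic Delaunay triangulation of the zeros. A \emph{flag} is a triangle together with one of its sides. Let $2\sqrt a$ be the length of that side and $\pi/2-\theta$ the opposite angle. The squared circumradius is then $S=a/\cos^2\theta$. The two flags of a side, which we call opposite, have $\theta+\theta'\ge0$.

The Voronoi cell of $z_j$ is a union of \emph{wedges} $\{-\theta'<\vt<\theta,\ s<a/\cos^2\vt\}$, one for each side issuing from $z_j$, with $\vt$ measured from that side. If $\theta,\theta'\ge0$, the side cuts the wedge into two right triangles, the \emph{half-wedges} of the two flags. Each flag occurs at both ends of its side. By Lemma~\ref{lem:sep},
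\begin{equation}\label{eq:sep}
a>0.07,\qquad S>0.36,\qquad\text{and }a>0.36\text{ if }\theta<0 .
\end{equation}

Let $I=[0.81,1.05]$. A flag is \emph{regular} if $a\in I$ and $\theta\ge1/6$. A triangle is \emph{good} if its three flags and the three opposite flags are regular. The \emph{reference half-wedge} is the part $0\le\vt\le\pi/6$ of $\mathfrak H$.

Put $s(z)=\min\{\min_j|z-z_j|^2,3/2\}$ and $\Omega=\{s=3/2\}$. The complement of $\Omega$ is covered by \emph{rays} $0\le s\le\tau$, where $\tau=\min\{a/\cos^2\vt,3/2\}$. The function $\varphi=g-\log W(s)$ is Lipschitz. By the Schwarz lemma, $\varphi\le\log(2/\lambda)<0.56$ for $s\le1$.

Since $\Delta g=2\pi\sum\delta_{z_j}-2$, every periodic Lipschitz function $m$ satisfies
\[
\int_{\mathbb T_N}(\tfrac12\nabla m\cdot\nabla g-m)\,dA+\sum_jm(z_j)=0 .
\]
We add this to the energy. On a ray, $\frac12\nabla m\cdot\nabla\log W-m=((1-s)m)'$. Therefore
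\begin{equation}\label{eq:identity}
E_N(u)=\rho_\circ N+\frac1{2\pi}\sum_j\int\cE\,d\vt+\int_\Omega\big(\Phi(g)+\tfrac12\nabla m\cdot\nabla\varphi-m\big)dA,
\end{equation}
where the energy of a ray is
\[
\cE=\int_0^\tau\big(\Phi(g)+\tfrac12\nabla m\cdot\nabla\varphi\big)ds+(1-\tau)m|_{s=\tau}-\rho_\circ .
\]

\subsection{The multiplier}
For $0.81\le\tau\le S_0$ let
\[
k(\tau)=c\,(1-18x+48x^2-32x^3),\qquad x=a_0/\tau,
\]
and extend $k$ by constants on both sides. Put $\eta=\tau^3k$ and $\chi=\tau^4k'$. Then $\chi=6ca_0(4a_0-3\tau)(4a_0-\tau)$ on $(0.81,S_0)$, while $-0.08\le k\le c$ and $\eta\ge-0.0424$.

Define $P=k(\tau)s^3$ on the rays and $P=cs^3$ on $\Omega$. This is a Lipschitz function on the torus, and for the triangular lattice it equals $P_0$.

Next we define a correction $Z$.
\begin{itemize}
\item On a half-wedge of a good triangle, $Z$ is the function $C$, transported from the reference half-wedge by the affine map that matches corresponding vertices.
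\item On a half-wedge of a non-good triangle whose opposite flag lies in a good triangle, $Z=(1-6\vt)_+\,C(z\sqrt{a_0/a})$, in the coordinates of the wedge.
\item Elsewhere $Z=0$.
\end{itemize}
These definitions agree on common boundaries, and $C(0)=0$, so $Z$ is Lipschitz.

Let $\nu=0.048$, $H_-=H1_{s<1}$ and $H_+=H1_{s>1}$. We choose
\[
m=(\lambda-1)^2+H_-v^2+\max\{\kappa\varphi+H_+-2\kappa P+Z,\,-\nu\},\qquad v=\min\{1,e^{\varphi+0.26}\}.
\]
The maximum equals $\kappa G+H_+-2\kappa P+Z$, where
\[
G=\max\{\varphi,\ell\},\qquad\ell=2P-(\nu+H_++Z)/\kappa .
\]
For $s\le1$ we have $-0.26\le\ell<0$. Moreover $\ell\ge-0.201$ for $s\le0.6$, and $\ell\le-0.1266$ for $s\le0.1$.

On $\Omega$ we have $\nabla m\cdot\nabla\varphi\ge0$. Also $\Phi$ is non-negative and lies above its tangent at $\log\lambda$. Hence the last integrand in \eqref{eq:identity} is at least
\begin{equation}\label{eq:void}
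\min\{\nu-(\lambda-1)^2,\ 2\kappa(cs^3+p)|_{s=3/2}\}\ge0.014 .
\end{equation}

On a ray, the gradient of the maximum vanishes where $G\ne\varphi$. Let $X(\varphi)$ be the primitive of $v^2$ with $X(0)=0$. We integrate the terms containing $2sH'=-h$ by parts, and complete the square in $\nabla G$. With
\[
j(\tau)=e(\tau)+\kappa\big(2(\tau-1)\eta-3\eta^2\big),\qquad U=G-P,
\]
the result is
\begin{multline}\label{eq:master}
\cE\ge j(\tau)-\frac\kappa3\chi(\tau)^2\tan^2\vt+\int_0^\tau\Big(\beta+\frac\kappa2|\nabla U|^2+\frac12\nabla Z\cdot\nabla G+4sH_-v'^2\Big)ds\\
+\big[(1-s)Z+bG+\varrho\big]_{s=\tau}.
\end{multline}
Here, for $s<1$,
\[
\beta=\Phi(g)-\Phi(\log W)-VX(\varphi),\qquad\varrho=h\,(G-X(\varphi))+(1-s)H(v^2-1),
\]
while for $s\ge1$ we have $\beta=\Phi(g)-(\lambda-1)^2-\kappa(G+p)$ and $\varrho=0$. Only the angular part of $H_-|\nabla v|^2$ has been discarded.

Let $b_0=(1-s)H-h/2$. If $\varphi\ge-0.26$, then $\varrho=h(G-\varphi)\ge0$. Otherwise $\varrho=h(G+0.26)+b_0(v^2-1)$. On $[0.6,1]$ the function $h$ decreases, so $H\le\frac h2\log\frac1s$ and $b_0\le0$. Thus $\varrho\ge0$ whenever $\tau\ge0.6$.

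\subsection{Restoring convexity}
Let $q=-0.87$ on $[0,0.1)$, let $q=1.73W^2-0.94W$ on $[0.1,0.6]$, and let $q=0$ beyond.

\begin{lemma}\label{lem:point}
Let $y=G+\hat p$. If $y_0\ge-0.0181$ and $|y_0|\le0.0021+0.03s^3$, then
\[
\beta\ge\fB(s,y_0)+\fB_y(s,y_0)(y-y_0)+q(s)(y-y_0)^2 .
\]
\end{lemma}

\begin{proof}
If $G=\varphi$, then $\beta=\fB(s,y)$. For $s<0.1$ we use $\fB_{yy}\ge-1/4$. For $0.1\le s\le1$, the function $\fB_{yy}$ is increasing on the relevant range, so it suffices to check the smallest values of $y$ and $y_0$. For $s>1$ we use that $\Phi$ lies above its tangents at positive points.

Now let $\varphi<G=\ell$. For $0.1\le s\le1$ we have $W(1+e^{-0.26})\ge1$, and differentiation shows that $\beta$ is a decreasing function of $\varphi\le0$. So $\beta\ge\fB(s,\ell)$, and the first case applies.

For $s<0.1$ we have $\beta\ge-0.26^2/8$ if $\varphi\ge-0.26$. Otherwise $\beta$ is quadratic in $v$, and
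\[
\beta\ge W\big(0.48+0.52W-(W+e^{0.52}(1-W))^{-1}\big)\ge-0.013 .
\]
The right side of the lemma is below $-0.013$, since $y-y_0\le-0.1244$.

For $s>1$, as $\Phi\ge0$, it suffices that the tangent of $\Phi$ at $\log\lambda+y_0$ be non-positive at $\log\lambda+y$. This holds if $y\le(1-\frac1{2\lambda})y_0-\frac12(1-\frac1\lambda)$, and hence if $y\le-0.073$. By \eqref{eq:max}, $y=2p+2P-(\nu+Z)/\kappa\le0.0533-0.1267$.
\end{proof}

\begin{lemma}\label{lem:poinc}
If $|P_1(s)|\le k_1s^3$, then for every Lipschitz function $F$,
\[
\int_0^{0.6}\big(\tfrac32\kappa sF'^2+q\,(F+P_1)^2\big)ds\ge0.07F(0.6)^2-0.013k_1^2 .
\]
\end{lemma}

\begin{proof}
Let $q_1=-0.9$ on $[0,0.1)$ and $q_1=\frac34q\ge0$ beyond. By Young's inequality, replacing $q(F+P_1)^2$ by $q_1F^2$ costs at most $0.013k_1^2$. The primitive $Y$ of $q_1$ with $Y(0)=0$ has $Y(0.6)\ge0.132$ and $\int_0^{0.6}Y^2ds/s\le0.014$.

Put $D=\int_0^{0.6}sF'^2ds$ and $F_1=F(0.6)$, so that $(F-F_1)^2\le D\log(0.6/s)$. Expanding about $F_1$ gives
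\[
\int_0^{0.6}q_1F^2\ge0.132F_1^2-2|F_1|\sqrt{0.014D}-0.252D .
\]
Add $0.492D$ and minimize over $D$.
\end{proof}

Lemma~\ref{lem:poinc} uses three quarters of the radial part of $\frac\kappa2|\nabla F|^2$.

\subsection{Short rays}
Let $j_0$ be the piecewise linear function whose nodes and values are given by the last row of the table below.

\begin{lemma}\label{lem:short}
If $0.07\le\tau\le0.6$, then $\cE\ge j_0(\tau)$.
\end{lemma}

\begin{proof}
Here $Z=0$. Put $n=1-v$ and $\alpha=W-(1-e^{-0.52})W^2$. If $n>0$, then
\[
\beta=\fB(s,-0.26)-2(\alpha-e^{-0.26}W)n+\alpha n^2.
\]
If $n=0$, then $\beta=\fB(s,\varphi)$ with $-0.26\le\varphi\le0.56$. In both cases $\beta\ge\alpha n^2-W(0.52-0.92W)_+$, and the last term has integral at most $0.0048$. Since $\alpha$ increases and $H$ decreases, the Cauchy--Schwarz inequality gives
\[
\int_0^\tau(\alpha n^2+4sHn'^2)ds\ge\mathsf Kn(\tau)^2,\qquad\frac1{\mathsf K}=\frac1{\int_0^\tau\alpha}+\frac1{8H(\tau)} .
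\]
We now minimize the boundary terms of \eqref{eq:master}. If $n(\tau)=0$, the minimum is at $\varphi=\ell$. Otherwise we minimize $b_0(n^2-2n)+\mathsf Kn^2$. We obtain $\cE\ge\min\{F_1,F_2\}$, where
\begin{gather*}
F_1=F_0+h\Big(\frac\nu\kappa-2\eta\Big),\qquad F_2=F_0+0.26h-\frac{(b_0)_+^2}{(b_0)_++\mathsf K},\\
F_0=e-3\kappa\eta^2-(1-\tau)\nu-0.0048 .
\end{gather*}
In units of $10^{-3}$, the values are as follows.
\[
\begin{array}{c|ccccccccc}
\tau&0.07&0.1&0.13&0.16&0.2&0.3&0.4&0.5&0.6\\\hline
h&29.0&43.9&58.2&71.5&87.2&115.2&127.2&125.3&112.3\\
H&108.8&102.4&95.7&89.0&80.1&59.5&42.0&27.8&16.8\\
e&92.3&89.4&84.7&78.9&70.3&48.8&30.8&17.4&8.6\\
F_1&47.1&47.8&46.6&44.2&40.0&27.8&17.0&9.4&4.6\\
F_2&-20.7&4.0&23.0&36.2&45.2&40.4&30.2&21.1&13.5\\\hline
j_0&-21&3.5&22&35&&26&&4.4&4.4
\end{array}
\]
The function $F_2$ is concave on $[0.07,0.2]$ and exceeds $F_1$ beyond. Also $F_1''<1$, and $F_1$ decreases on $[0.5,0.6]$. So the inequality holds between the nodes as well.
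\end{proof}

\section{Nearly Equilateral Triangles}

\subsection{The explicit part}
We record that
\begin{gather*}
j(0.81)=0.00436,\quad j(0.87)=0.00178,\quad j(S_0)=0.002793,\quad j'(S_0)=0.01744,\\
j\ge-5\cdot10^{-5}\text{ on }[0.81,1.5],\qquad j'\ge0.009\text{ on }[1.05,1.5].
\end{gather*}
On $(0.81,S_0)$,
\begin{equation}\label{eq:jpp}
j''=e''+2\kappa\big(2\eta'-3\eta'^2+(\tau-1-3\eta)\eta''\big)\ge1.08\,(1.171-\tau).
\end{equation}
The function $j''$ is almost linear. Its values at $0.81,a_0,1,1.1,1.2,S_0$ are $0.394$, $0.291$, $0.191$, $0.082$, $-0.0304$, $-0.0410$.

Put $\vt_a(x)=\arccos\sqrt{a/x}$ and $L_\mu(\tau)=j(S_0)+\mu(\tau-S_0)$, and let
\[
n_\mu=L_\mu(\tau)-j(\tau)+\frac\kappa3\chi(\tau)^2\tan^2\vt,\qquad\cN_\mu(a)=\int_0^{\vt_a(S_0)}n_\mu\,d\vt .
\]
For $0\le\mu\le0.0025$, the facts above show that $L_\mu\ge j$ on $[0.87,S_0]$, and that $n_\mu\le0$ for $\tau\ge S_0$.

\begin{lemma}\label{lem:N}
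There is $\mu_0\in[0.0007,0.001]$ such that, for $a=a_0+\delta\in I$,
\[
\cN_{\mu_0}(a)\le\cN_{\mu_0}(a_0)-\mathsf g(\delta)\delta^2,\qquad\mathsf g(\delta)=0.035-0.095\delta+0.05\delta^2\ge0.0224 .
\]
\end{lemma}

\begin{proof}
Choose $\mu_0$ so that $\cN_{\mu_0}'(a_0)=0$. The flux of $\nabla\varphi_0$ through $\partial\mathfrak H$ is $(\tau-1)d\vt$. Dilating $\mathfrak H$ and applying Green's formula to $P_0$, we find
\[
\mu_0=\fint\tau e'+2\kappa\fint\tau\eta+2\kappa\fint r\tau\eta' .
\]
The first two terms are $-0.00254$ and $0.00339$. The third has modulus at most $10^{-4}$, by \eqref{eq:U0} and since $\tau\eta'$ has standard deviation below $0.036$.

Let $x=S_0-a$ and $t_*=\sqrt{x/a}$. With $\tau=a(1+t^2)$,
\[
\cN_{\mu_0}''(a)=-\frac1a\int_0^{t_*}\tau j''dt+\frac{(j'(S_0)-\mu_0)S_0}{2a^2t_*}+\frac\kappa{3a}\int_0^{t_*}\tau(\chi^2)''t^2dt .
\]
The cubic $\tau(\chi^2)''$ is concave and decreasing here. By Jensen's inequality its mean with respect to $t^2dt$ is at most $1.95$. So \eqref{eq:jpp} gives
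\[
-\tfrac12\cN_{\mu_0}''\ge\frac{0.54t_*}a\big(0.8316x-0.5334x^2-0.0462\big)-\frac{0.00506}{a^2t_*}-\frac{0.0356t_*^3}a .
\]
At $a=0.81,0.86,a_0,0.95,0.975,1,1.05$, the right side equals $0.0678$, $0.0502$, $0.0356$, $0.0236$, $0.0172$, $0.0113$, $0.0008$. On $I$ it exceeds $0.035-0.285\delta+0.3\delta^2$ by at least $2\cdot10^{-4}$. Integrate twice.
\end{proof}

\subsection{The area multiplier}
On a half-wedge of a good triangle let $t=\tan\theta$. We use coordinates $(x,y)\in[0,1]^2$ with $\tan\vt=tx$ and $s=y\tau$. They are preserved by the affine map, and
\[
\tau=a+(S-a)x^2\in[0.81,1.4],\qquad d\vt=\frac{t\,dx}{1+t^2x^2}=\frac{at}\tau dx .
\]
We transport $\varphi_0,P_0,U_0,\Gamma,M,C$ and $r$ by this map. A superscript $0$ marks a value on the reference half-wedge, and $\delta$ an increment from that value. Thus $\delta\tau=\tau-\tau^0$ and $\delta P=P-P_0=y^3\delta\eta$. Since $a\ge0.81$ and $S\ge1.08$, we have $\tau^0\le1.12\tau$.

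With $C,\varphi_0,r$ evaluated at $(x,1)$, define
\[
\mathsf f(\tau,x)=(1-\tau)C+b(\tau)\varphi_0-2\kappa r\frac\tau{\tau^0}\delta\eta+\tau\int_0^1\Big(\fB(y\tau,\Gamma)+\fB_y(y\tau,\Gamma)\big(\hat p(y\tau)-\hat p(y\tau^0)\big)\Big)dy .
\]
As before, $\fB_y$ is the derivative of $\fB$ in its second argument.

\begin{lemma}\label{lem:f}
We have $\mathsf f_{\tau\tau}\ge-0.0157$ between $\tau^0$ and $\tau$, and $|\mathsf f-\tau\mathsf f_\tau|\le0.0084$ at $\tau^0$. The number $\mu_1=\int_0^1\mathsf f_\tau(\tau^0,x)dx$ lies in $[0.0005,0.0015]$.
\end{lemma}

\begin{proof}
We use \eqref{eq:U0} and Lemma~\ref{lem:Gamma}. The contributions to $\mathsf f_{\tau\tau}$ are bounded below as follows:
\begin{itemize}
\item $-0.0062\cdot1_{\tau<1}$ from $b$, since $0\le b''\le0.34$;
\item $-0.0027$ from $r$, since $|(\tau\eta)''|\le0.49$;
\item $-0.0017$ from $\fB$, since $\partial_\tau^2(\tau\fB(y\tau,\Gamma))\ge-2.1\,\Gamma^2/\tau$;
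\item $-0.0784(\tau-1)_+/(2\tau)-0.0001\ge-0.0113$ from the last term.
\end{itemize}
At $\tau=\tau^0$,
\[
\mathsf f-\tau\mathsf f_\tau=C+(b-\tau b')\varphi_0+2\kappa r\tau\eta'-\int_0^\tau(s\fB_s+sE\hat p')ds .
\]
The five terms have modulus at most $0.0064$, $0.00012$, $0.00072$, $0.0002$ and $0.0009$.

Next, $\fint\tau M=\av M+\frac14\av{\nabla M\cdot\nabla s}$. Using \eqref{eq:M} and \eqref{eq:meanM}, we get
\begin{multline*}
\mu_1=\av{E(\tfrac12\log s+s\hat p')}+\av{E\varphi_0+\fB+s\fB_s}\\
+\fint\Big(2\kappa\tau(U_0-\gamma)+\tau b'\varphi_0+b(\tfrac12\log\tau+\varphi_0)\Big)-2\kappa\fint r\tau\eta' .
\end{multline*}
Split $E=\gamma Q+Q(\Gamma-\gamma)+E_1$ in the first term. In units of $10^{-4}$, the part $\gamma Q$ gives a number in $[8.3,9.8]$, by \eqref{eq:Q}. The second part contributes only where $s>a_0$, and together with $E_1$ it gives a number in $[-1.8,1.5]$. The other three terms lie in $[0,2.3]$, $[-0.4,0.2]$ and $[-1,1]$.
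\end{proof}

From now on $\mu=\mu_0+\mu_1\in[0.0012,0.0025]$.

For $u_\triangle$ itself, with $Z=0$ or $Z=C$, neither truncation is active and \eqref{eq:master} is an equality. Hence
\[
\rT-\rho_\circ=\fint\Big(j-\frac\kappa3\chi^2\tan^2\vt\Big)+R_0,\qquad R_0=\frac\kappa2\|\nabla U_0\|^2+\av{\fB(s,\Gamma)}+\fint b\varphi_0\le6.3\cdot10^{-5},
\]
and the terms containing $C$ sum to zero. The first mean equals $\fint e+\frac\kappa2(\|\nabla\varphi_0\|^2-\|\nabla U_0\|^2)$, and $\fint e<0$. So $\rT-\rho_\circ\le5.5\cdot10^{-4}$. Consequently
\begin{equation}\label{eq:Ntri}
\cN_\triangle:=\frac\pi6\big(L_\mu(1)-\rT+\rho_\circ\big)=\cN_\mu(a_0)-\frac\pi6R_0\ge9\cdot10^{-4}.
\end{equation}
The \emph{excess} of a half-wedge is $\cN_\triangle+\int(\cE-L_\mu(\tau))d\vt$. The excess of a whole wedge is defined in the same way, with $2\cN_\triangle$.

\subsection{The excess of a good triangle}

\begin{prop}\label{prop:good}
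Choose one half-wedge for each flag of a good triangle. The sum of the three excesses is at least $0.001\,\cD$.
\end{prop}

\begin{proof}
\emph{Geometry.} Let $\bar a$ be the mean of the $a_i$. Put $\cV=\sum(a_i-\bar a)^2$ and $\cY=3(\bar a-a_0)^2$, so that $\cD=\cV+\cY$. Let $A$ be the Euclidean area and $T=\sum t_i$. The $t_i$ are the cotangents of the angles, so
\begin{gather*}
t_i=\frac{3\bar a-2a_i}A,\qquad\sum_{i<j}t_it_j=1,\qquad\sum a_it_i=A,\\
\cV=\frac{A^2(T^2-3)}6,\qquad S=\frac{A(T-t_1t_2t_3)}2 .
\end{gather*}
Since $a_i\in I$, we have $A\ge1.402$, $\cV\le0.0384$ and $0.3758\le t_i\le0.779$. Thus $\zeta=T-\sqrt3$ lies in $[0,0.882\cV]$, and $\omega_i=\sqrt3\,t_i$ lies in $[0.65,1.35]$.

Put $R=S-4\bar a/3$. Schur's inequality $9t_1t_2t_3\ge4T-T^3$ gives $0\le R\le T^2\cV/(9\bar a)$. Hence $(\bar a-a_0)R\le0.0217\,\cD$ and $R^2\le0.0071\cV$. As
\[
\delta\tau_i=(1-x^2)(a_i-\bar a)+(1+x^2/3)(\bar a-a_0)+x^2R,
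\]
we obtain, with norms in $L^2([0,1],dx)$,
\begin{equation}\label{eq:d}
\begin{gathered}
d_0^2:=\sum\|\delta\tau_i\|_2^2\le0.59\cV+1.3\cY,\qquad d_1^2:=\sum\|x\delta\tau_i\|_2^2\le0.113\cV+0.52\cY,\\
d_2^2:=\sum(\delta S-\delta a_i)^2\le1.07\cV+0.16\cY .
\end{gathered}
\end{equation}

\emph{Expansion.} On a half-wedge write $G=\varphi_0+\psi$ and $U=U_0+\tilde U$, so that $\psi=\tilde U+\delta P$. Apply Lemma~\ref{lem:point} in \eqref{eq:master}, with $y_0=\Gamma$. The terms that are linear in $\psi$ or in $\delta P$ are
\[
\iint\big(\tfrac12\nabla M\cdot\nabla\psi+\fB_y(s,\Gamma)\psi\big)ds\,d\vt+\int b\psi\,d\vt-\kappa\iint\nabla U_0\cdot\nabla\delta P\,ds\,d\vt .
\]
On the reference half-wedge the first two terms sum to zero, by \eqref{eq:M} and reflection, and the third equals $-2\kappa\int r\,\delta\eta\,d\vt$. We subtract these two identities, multiplied by the Jacobian $J=a\omega/a_0$. What remains is expressed by
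\begin{align*}
\cL_1(F,\psi)&=\frac12\iint_{\rm ref}\big((\omega-J)\,\partial_1F\,\partial_1\psi+(\omega^{-1}-J)\,\partial_2F\,\partial_2\psi\big)ds\,d\vt,\\
\cL_2(\psi)&=\int_0^\tau\big(\fB_y(s,\Gamma)-\fB_y(s^0,\Gamma)\big)\psi\,ds+\Big(b(\tau)-\frac\tau{\tau^0}b(\tau^0)\Big)\psi(\tau).
\end{align*}
Here $\partial_1$ is taken along the side, and $\partial_2$ across it. Lemma~\ref{lem:poinc}, with $F=\tilde U$ and $P_1=\delta P$, now gives
\begin{multline}\label{eq:expand}
\int\cE\,d\vt\ge\int(L_{\mu_0}-n_{\mu_0})d\vt+\int\mathsf f\,d\vt+\iint\Big(\frac\kappa2|\nabla U_0|^2+\frac12\nabla C\cdot\nabla\varphi_0\Big)ds\,d\vt\\
+\cL_1(C,\delta P)+\Big[\cL_1(M,\tilde U)+\frac\kappa{16}\iint|\nabla\tilde U|^2ds\,d\vt\Big]\\
+\int\Big[\cL_2(\tilde U+\delta P)+\mathcal Q-0.013\frac{(\delta\eta)^2}{\tau^6}\Big]d\vt,
\end{multline}
where $\mathcal Q=0.07\tilde U(0.6)^2+\frac\kappa4\int_0^\tau s\tilde U'^2ds$. We sum over the three half-wedges and estimate the six terms in turn.

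\emph{First term.} By the sign of $n_{\mu_0}$ and Lemma~\ref{lem:N}, the sum is at least
\[
\sum\int L_{\mu_0}d\vt-3\cN_{\mu_0}(a_0)+0.0224\,\cD+0.0126\sum(a_0-a_i)_+^2 .
\]

\emph{Second term.} Let $\Theta(x)=\sum F(t_i)-3F(1/\sqrt3)$, where $F(t)=t/(1+t^2x^2)$. Since $\sum\tau_iF(t_i)=A$, Taylor's formula shows that the sum is at least its reference value plus
\[
\mu_1(A-\pi/2)+\int_0^1(\mathsf f-\tau\mathsf f_\tau)|_{\tau^0}\,\Theta\,dx-0.00785\sum\int(\delta\tau)^2d\vt .
\]
We have $F'(1/\sqrt3)\le1-\frac58x^2$, and $-\frac12F''\ge\min\{0.8x^2,0.44\}$ on our range. Also $\sum(t_i-1/\sqrt3)^2\ge4\zeta/\sqrt3$. So $\Theta\le\zeta(1-2.4x^2)_+$. As $\int_0^1\Theta=0$, it follows that $\int_0^1|\Theta|\le0.76\cV$. By Lemma~\ref{lem:f}, the middle term is at least $-0.0064\cV$.

\emph{Third term.} On each half-wedge it has the form $\omega X_1+X_2/\omega$, with constants satisfying $|X_1|+|X_2|\le1.06\cdot10^{-4}$. Both $\sum(\omega_i-1)$ and $\sum(1/\omega_i-1)$ lie in $[0,9.6\cV]$. So we lose at most $0.0011\cV$ from the reference value. The reference values of the second and third sums add up to $\frac\pi2R_0$.

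\emph{Fourth term.} We have $|\omega-J|\le1.49|\delta a|$ and $|\omega^{-1}-J|\le5.09|\delta S-\delta a|$. On the reference half-wedge, the norms of $\partial_1\delta P$ and $\partial_2\delta P$ are
\[
(6\sqrt3)^{-1/2}\|6\delta\eta-x\partial_x\delta\eta\|_2\qquad\text{and}\qquad(2\sqrt3)^{-1/2}\|\partial_x\delta\eta\|_2 .
\]
Moreover $|\delta\eta|\le0.28|\delta\tau|$, $|\eta''|\le0.57$ and $0\le\eta'(\tau)\le0.3071-0.149x^2$. Hence
\[
\|\partial_x\delta\eta\|_2\le0.256|\delta S-\delta a|+0.345\|x\delta\tau\|_2 .
\]
By \eqref{eq:d}, $0.256d_2+0.345d_1\le0.4\sqrt{\cD}$. Lemma~\ref{lem:C} then bounds the modulus of the sum by
\[
0.00268\sqrt{\cD}\,\big(0.777d_0+1.094d_2+0.185\sqrt{\cD}\big)\le0.0052\,\cD .
\]

\emph{Fifth term.} Completing the square, we lose at most
\[
\frac{\pi\|\nabla M\|^2}{6\kappa}\big(1.65\,\cD+16.9d_2^2\big)\le0.0015\cV+0.0004\cY .
\]

\emph{Sixth term.} We have $\tilde U(s)^2\le\mathcal Q\,(14.3+12.2|\log(s/0.6)|)$. For every $s'$ between $s$ and $s^0$,
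\[
|s'\fB_{sy}(s',\Gamma)|\le(1-s')_+\big(|4W^2-W|+0.11W^2\big)(s')\,(0.0021+0.0296s'^3).
\]
The integral of this majorant is less than $0.008$, and the mean of $|\log(s'/0.6)|$ against it is less than $0.5$. Also $\tau\le1.16\tau^0$. The coefficient of $\psi(\tau)$ in $\cL_2$ is at most $0.0071|\delta\tau|$ if $\tau\ge a_0$, and at most $0.0172|\delta\tau|$ otherwise. It vanishes if $\tau>1.16$.

For $\tau\ge a_0$ we therefore have
\[
|\cL_2(\tilde U+\delta P)|\le0.0161|\delta\tau|\big(\sqrt{23\mathcal Q}+|\delta\eta|\big),\qquad|\delta\eta|\le0.253|\delta\tau| ,
\]
so the integrand is at least $-0.0071(\delta\tau)^2$. For $\tau<a_0$ the two constants become $0.0262$ and $0.28$, and the integrand is at least $-0.015(\delta\tau)^2$.

The second case requires $a<a_0$, $\vt<0.334$ and $x^2(S-a)<|\delta a|$. As $S-a\ge0.173$, it implies $|\delta\tau|\le1.75|\delta a|$. Its extra cost is thus below $0.009(a_0-a)_+^2$, which the first term absorbs.

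\emph{Conclusion.} Since $d\vt\le0.779\,dx$, the remaining terms in $(\delta\tau)^2$ cost at most $0.015\cdot0.779\,d_0^2\le0.0069\cV+0.0152\cY$. The losses add up to at most $0.0211\cV+0.0208\cY$. Finally $\sum\int\tau\,d\vt=A$ and $\sum\theta_i=\pi/2$, so that
\[
\sum\int L_{\mu_0}d\vt-3\cN_{\mu_0}(a_0)+\mu_1\Big(A-\frac\pi2\Big)+\frac\pi2R_0=\sum\int L_\mu\,d\vt-3\cN_\triangle .\qedhere
\]
\end{proof}

\section{The Remaining Triangles}

Let $\epsilon=1.5\cdot10^{-4}$, so that $\cN_\triangle\ge6\epsilon$. To each flag of a non-good triangle we assign a \emph{credit}. It is $-\epsilon$ if the flag is regular, $-4\epsilon$ if $\theta<0$ and $a<0.81$, and $2\epsilon$ in all other cases.

\begin{prop}\label{prop:bad}
If both flags of a side have non-negative angle, then each half-wedge of a non-good triangle on that side has excess at least its credit plus $10^{-6}$. If one angle is negative, then each wedge on that side has excess at least the sum of the two credits plus $2\cdot10^{-6}$.
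\end{prop}

\begin{proof}
\emph{The bound on a ray.} For $\tau\ge0.6$, apply Lemma~\ref{lem:point} with $y_0=0$ and then Lemma~\ref{lem:poinc}. In $bG=b\eta+bU$, absorb $bU$ by $0.07U(0.6)^2$ and one tenth of the remaining radial gradient term. This gives
\begin{multline}\label{eq:crude}
\cE\ge L_\mu-n_\mu-\Lambda+(1-\tau)Z(\tau)\\
+\int_0^\tau\Big(\frac{9\kappa}{80}U_{\rm rad}^2+\frac\kappa2U_{\rm ang}^2+\frac12\nabla Z\cdot\nabla(U+P)\Big)ds,
\end{multline}
where $U_{\rm rad}$ and $U_{\rm ang}$ are the polar components of $\nabla U$, and
\[
\Lambda(\tau)=0.013k^2-b\eta+b^2\big(3.6+15.3\log(\tau/0.6)\big).
\]
For $\tau\ge0.81$ we have $0\le\Lambda_+\le1.4\cdot10^{-5}+0.02(a_0-\tau)_+^2$.

Put $d=L_\mu-j+\Lambda_+$ for $\tau\ge0.81$, and $d=d(0.81)$ for smaller $\tau$. The values of $j$ listed above give
\[
d\le0.0027,\qquad d(0.81)\le-0.0018,\qquad d\ge-0.043(0.87-\tau)_+\text{ on }[0.81,S_0],
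\]
and $d'\ge0.03$ on $[0.81,0.87]$. The function $j-\Lambda$ decreases on $[0.6,0.81]$. So, with Lemma~\ref{lem:short},
\begin{equation}\label{eq:def}
L_\mu-\cE\le d+\frac\kappa3\chi^2\tan^2\vt\qquad\text{if }Z=0\text{ and }\tau\ge0.11 .
\end{equation}

Let $\cN^+(a)$ be the integral of the right side of \eqref{eq:def} over $0\le\vt\le\vt_a(S_0)$, with $\cN^+(a)=0$ if $a\ge S_0$. The positive part of the integrand on $\tau>S_0$ has integral below $2\cdot10^{-7}$, which the constants below allow for. If $a\ge0.6$, the integrand increases on $0.81\le\tau\le0.87$, so it changes sign at most once before $S_0$. Every integral from $0$ to $\theta$ is then at most $\max\{0,\cN^+(a)\}$.

For $a=a_0+\delta\in I$, Lemma~\ref{lem:N} and \eqref{eq:Ntri} give
\begin{equation}\label{eq:Nplus}
\cN^+(a)\le\cN_\triangle+4.2\cdot10^{-5}+\mu_1\int_{a_0}^a\sqrt{S_0/x-1}\,dx-\mathsf g(\delta)\delta^2+0.004(a_0-a)_+^2 .
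\end{equation}
At both ends of $I$, the right side is below $\cN_\triangle-3.1\cdot10^{-4}$.

\emph{Regular flags.} We estimate the terms of \eqref{eq:crude} that contain $Z=(1-6\vt)_+C$. Let $X_1$ and $X_2$ be the $L^2(ds\,d\vt)$-norms of $C_{\rm rad}$ and $C_{\rm ang}$ on the reference half-wedge. Use Wirtinger's inequality and the circle means of Lemma~\ref{lem:C} for $s\le a_0$, and the bound on $|C|$ beyond. This gives
\[
36\iint_{\vt<1/6}\frac{C^2}s\,ds\,d\vt\le X_2^2+1.93\cdot10^{-5}.
\]
So the squared norm of $Z_{\rm ang}$ is at most $4X_2^2+3.86\cdot10^{-5}$. Completing the squares in $U$ costs at most
\[
(4.45X_1^2+4X_2^2+3.86\cdot10^{-5})/(8\kappa)\le6.4\cdot10^{-5}.
\]
By Green's formula, the other terms containing $Z$ equal
\[
\int(6\eta-2\chi\tan^2\vt+1-\tau)Z\,d\vt-\frac12\iint Z\Delta P\,ds\,d\vt .
\]
For $\vt\le1/6$, the bracket differs from $-r$ by at most $0.93|\delta|$. Direct differentiation gives
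\[
\Delta P=cs^2\frac\delta a\,(36-576x+960x^2),\qquad x=a_0/\tau,
\]
so $\frac12\int_0^\tau|\Delta P|ds\le1.37|\delta|$. These terms thus cost at most $0.00123|\delta|+1.2\cdot10^{-6}$. Since $0.0021|\delta|-\mathsf g(\delta)\delta^2+0.004(a_0-a)_+^2\le3.8\cdot10^{-5}$ on $I$, \eqref{eq:Nplus} shows that the excess is at least $-1.46\cdot10^{-4}$.

In all remaining cases $Z=0$.

\emph{Flags with $a\in I$ and $0\le\theta<1/6$.} The integral of \eqref{eq:def} is at most $0.0027/6+3\cdot10^{-5}<\cN_\triangle-2\epsilon$.

\emph{Flags with $\theta\ge0$ and $a>1.05$.} The integral of $n_\mu$ decreases in $a$, because $j'>\mu$ and $\chi^2$ decreases. So the bound \eqref{eq:Nplus} at $a=1.05$ persists.

\emph{Flags with $\theta\ge0$ and $0.6\le a<0.81$.} With $t=\sqrt{\tau/a-1}$,
\[
\frac{d\cN^+}{da}=\int_{0.81}^{S_0}\Big(d'-\frac{\kappa\chi^2}{6a}\Big)\frac{d\tau}{2at}-\frac{d(S_0)}{2at(S_0)} .
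\]
We have $\frac\kappa{6a}\int\chi^2d\tau\le0.0016$ and $\frac\kappa{6a}\chi^2<0.03$. So the primitive of the bracket is non-negative, and it ends above $d(S_0)$. As $1/t$ decreases, the derivative is positive. Hence $\cN^+(a)\le\cN^+(0.81)$.

\emph{Flags with $\theta\ge0$ and $a<0.6$.} We have $\int\chi^2d\tau=0.01750$ and $\int\chi^2d\tau/\tau=0.01947$. Since $d\vt=d\tau/(2\tau t)$, Jensen's inequality shows that for $a\le0.81$ the positive part of \eqref{eq:def} on $\tau\ge0.81$ has integral at most
\[
\Xi(a)=0.0027\big(\vt_a(S_0)-\vt_a(0.81)\big)+0.00107\sqrt{0.9/a-1}.
\]
For $0.2\le a\le0.6$ we have $\Xi(a)-0.0018\,\vt_a(0.81)\le5\cdot10^{-4}$, which suffices. The values at $a=0.2,0.4,0.6$ are $3.8$, $2.2$ and $4.9$ times $10^{-4}$.

For $0.07\le a\le0.2$ we have $\Xi\le0.0039$. Extend $j_0$ by the constant $0.0041$ to $(0.6,0.81]$, where it is still a lower bound for $\cE$, and let
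\[
\mathcal I(a,x)=\int_0^{\vt_a(x)}(j_0-L_\mu)d\vt,\qquad0.36\le x\le0.81 .
\]
This increases with $x$, and $S>0.36$ by \eqref{eq:sep}. So it suffices to show that $\mathcal I(a,0.36)>0$ and $\mathcal I(a,0.81)>0.004$.

For $a\ge0.1$ the integrand is positive, and the range $0.13\le\tau\le0.3$ alone contributes more than $0.009$. For $a\le0.1$, differentiation shows that $\mathcal I$ increases with $a$, since $j_0'\ge0.6$ below $0.13$ and $j_0'\ge-0.11$ above. At $a=0.07$ we use $\int\tau\,d\vt=a\tan\vt$ and $L_\mu\le0.00135+0.0012\tau$ to find
\[
\mathcal I(0.07,0.36)\ge0.0048-0.0017,\qquad\mathcal I(0.07,0.81)\ge0.0061-0.0020 .
\]

\emph{Wedges with a negative angle.} Both triangles are non-good, $a>0.36$, and $\vt$ ranges over an interval not containing $0$. So $\int(L_\mu-\cE)d\vt$ is at most the integral over $\vt>0$ of the positive part of \eqref{eq:def}.

For $a\in I$ this is at most $\cN^+(a)+0.032(0.87-a)_+^{3/2}$, which is below $\cN_\triangle+1.5\cdot10^{-4}$ by \eqref{eq:Nplus}. The same bound holds for $a>1.05$. The excess is then at least $5\epsilon$, while the two credits add up to at most $4\epsilon$.

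For $0.36<a<0.81$ the integral is at most $\Xi(a)\le0.00202$. The excess is then at least $-2.2\cdot10^{-4}$, while the two credits add up to $-2\epsilon$.
\end{proof}

\section{Proofs of the Main Results}

\subsection{Proof of Theorem~\ref{thm:periodic}}
The zeros are simple by Lemma~\ref{lem:sep}. The rays have total angle $2\pi N$ and cover the complement of $\Omega$. So $\frac1{2\pi}\sum_j\int L_\mu\,d\vt=NL_\mu(1)-\mu\int_\Omega dA$. There are $6N$ wedges, counting degenerate ones. Since $\mu<0.014$, the relations \eqref{eq:identity}, \eqref{eq:void} and \eqref{eq:Ntri} give
\[
E_N(u)\ge\rT N+\frac1{2\pi}\,(\text{the sum of all excesses}).
\]
By Propositions~\ref{prop:good} and~\ref{prop:bad}, the lower bound follows once we show that the credits have a non-negative sum.

Call a flag \emph{thin} if $a\in I$ and $\theta<1/6$. A triangle with all $a_i\in I$ has $\tan\theta_i\ge0.37$, so its flags are regular. If it is not good, its total credit is $-3\epsilon$, and one of its opposite flags is thin. Different triangles give different thin flags.

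Now consider a triangle with some $a_i\notin I$ and with $n$ thin flags. If it has a flag of credit $-4\epsilon$, that flag belongs to its longest side. The other two flags then have credit $2\epsilon$, so the total is $0$, and $n=0$. Otherwise the total is at least $2\epsilon+2n\epsilon-(2-n)\epsilon=3n\epsilon$. Thus each thin flag pays for the triangle opposite to it, and the sum of the credits is non-negative.

For the upper bound, let $F$ be the quasi-periodic function that equals $u_\triangle/|u_\triangle|$ on a period square. We have $\Pi u_\triangle=u_\triangle$, and $K$ has Gaussian decay. So, integrating over that square, $\int\Pi F\,\bar u_\triangle\,dA=\int|u_\triangle|dA+O(\sqrt N)$. By the Cauchy--Schwarz inequality, $\int|\Pi F|^2dA\ge(1-\rT)N-O(\sqrt N)$. Hence
\[
E_N(\Pi F)\le\int_{\mathbb T_N}|\Pi F-F|^2dA=N-\int_{\mathbb T_N}|\Pi F|^2dA\le\rT N+O(\sqrt N).\qed
\]

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:proj}}
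Fix a large even $N$. By Theorem~\ref{thm:periodic}, $E_N\ge\rT N$ on $\mathcal H_N$. Optimizing over constant multiples turns this into
\[
\Big(\int_{\mathbb T_N}|u|\,dA\Big)^2\le(1-\rT)N\int_{\mathbb T_N}|u|^2dA,\qquad u\in\mathcal H_N .
\]
If $F$ is quasi-periodic and $|F|\le1$, then $\int_{\mathbb T_N}|\Pi F|^2\le\int_{\mathbb T_N}|\Pi F|$. It follows that $\int_{\mathbb T_N}|\Pi F|^2dA\le(1-\rT)N$.

Now let $|F|\le1_{\D(0,R)}$. In the formula $\int_\C|\Pi F|^2dA=\iint K(z,\zeta)F(\zeta)\overline{F(z)}\,dA\,dA$, cut the plane into period squares. Each diagonal term differs from its periodized version by $O(\sqrt N)$. The off-diagonal terms contribute $O(\sqrt N)$ per square. Letting first $R$ and then $N$ tend to infinity, we get
\begin{equation}\label{eq:proj}
\int_\C|\Pi F|^2dA\le(1-\rT+o(1))R^2,
\end{equation}
uniformly in $F$.

For a polynomial $f\neq0$, put $u=fe^{-|z|^2/2}$ and $F=1_{\D(0,R)}u/|u|$. Since $\Pi$ is an orthogonal projection on $L^2(\C)$ that fixes $u$,
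\[
\int_\C(|u|-1_{\D(0,R)})^2dA=\int_\C|u-F|^2dA\ge R^2-\int_\C|\Pi F|^2dA\ge(\rT-o(1))R^2 .
\]
So $\rC^*\ge\rT$. By Wennman's theorem and the inequality $\rC\le\rT$, Theorem~\ref{thm:main} follows.

For any $F$ with $|F|\le1$, the function $1_{\D(0,R)}\Pi F-\Pi(1_{\D(0,R)}F)$ has squared norm $O(R)$. So \eqref{eq:proj} gives the upper bound in Corollary~\ref{cor:proj}. It is attained by $F=u_\triangle/|u_\triangle|$, by the Cauchy--Schwarz argument of the previous subsection applied on $\D(0,R)$. \qed

\end{document}
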